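\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Royden's theorem for strata of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-hyperelliptic components of the projectivized strata of holomorphic abelian differentials have no non-trivial holomorphic automorphisms and are pairwise non-isomorphic, in every genus and for all orders of the zeros.
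\end{abstract}

\maketitle

\section{Introduction}

A theorem of Royden \cite{royden} implies that for $g\geq 3$ the moduli space of curves $\cM_g$, viewed as a complex orbifold, has no automorphism other than the identity. Earle and Kra \cite{earlekra} extended it to curves with marked points. Holomorphic maps between different moduli spaces of curves were classified, in a range of genera, by Antonakoudis, Aramayona and Souto \cite{aas} and by De Pool and Souto \cite{depoolsouto}. Farb \cite{farb} proved that for $g\geq 3$ and $h\leq g$ the period map is the only non-constant holomorphic map from $\cM_{g,n}$ to the moduli space $\cA_h$ of principally polarized abelian varieties. Analogous results for certain finite covers of $\cM_g$ are due to Serv\'an \cite{servan} and Zhong \cite{zhong}. The general problem of establishing such rigidity properties for the moduli spaces of algebraic geometry is discussed in \cite{farbsurvey}.

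Let $\mu=(m_1,\dots,m_n)$ be a partition of $2g-2$. The stratum $\cH(\mu)$ parametrizes pairs $(C,\omega)$, where $C$ is a smooth curve of genus $g$ and $\omega$ is a holomorphic $1$-form with unordered zeros of orders $m_1,\dots,m_n$. The projectivized stratum $\cP(\mu)=\cH(\mu)/\C^*$ is an orbifold of dimension $2g-2+n$. Its connected components were found by Kontsevich and Zorich \cite{kz}. The hyperelliptic ones are finite quotients of moduli spaces of pointed rational curves, and so belong to the classical theory. For the others, the analogue of Royden's theorem has, to our knowledge, remained open. The proofs in \cite{aas, depoolsouto, farb} rest on the structure of the mapping class group, and much less is known about the fundamental group of a stratum. It was described in genus $3$ by Looijenga and Mondello \cite{lm}, and its image in the mapping class group was determined for $g\geq 5$ by Calderon and Salter \cite{cs}.

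We prove Royden's theorem for all non-hyperelliptic components. These occur for $g\geq 3$. Throughout, maps are holomorphic maps of orbifolds.

\begin{thm}\label{main}
Let $\cH$ and $\cH'$ be non-hyperelliptic components of strata, of any genera, and let $\cP$ and $\cP'$ be their projectivizations.
\begin{enumerate}[label=(\alph*)]
\item Every biholomorphism $\cP\to\cP$ is isomorphic to the identity.
\item If $\cP$ and $\cP'$ are biholomorphic, then $\cP=\cP'$.
\item If $\phi:\cH\to\cH'$ is a biholomorphism, then $\cH=\cH'$ and $\phi$ maps every $\C^*$-orbit to itself.
\end{enumerate}
\end{thm}

Thus the complex structure of a component determines the genus, the orders of the zeros and the spin parity. We deduce Theorem \ref{main} from a uniqueness property of the universal curve over $\cP$. Write $\cM_{h,[m]}=[\cM_{h,m}/S_m]$ for the moduli space of curves of genus $h$ with $m$ unordered marked points.

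\begin{thm}\label{families}
Let $\cP$ be a non-hyperelliptic component of genus $g$, let $2\leq h\leq g$ and $0\leq m\leq 2g-2$, and let $f:\cP\to\cM_{h,[m]}$ be a proper holomorphic map. Then $h=g$, and $f$ is isomorphic to a map $(C,[\omega])\mapsto (C,S)$, where $S$ is a set of zeros of $\omega$.
\end{thm}

We also obtain a version of Farb's theorem. For $h\leq g$, the period map is the only holomorphic map $\cP\to\cA_h$ whose monodromy around the degeneration of a cylinder has infinite order; see Corollary \ref{period}. Our argument does not show that this hypothesis, or properness in Theorem \ref{families}, can be weakened to non-constancy.

The proof does not require generators for $\pi_1(\cH)$. To every simple closed curve transverse to a straight foliation we attach an element of $\pi_1(\cH)$, called its twist. Twists satisfy braid and commutation relations, and a surgery expresses all of them in terms of very simple ones when the surface consists of one cylinder. In a symplectic representation of rank at most $2g$, we find that a twist acts either centrally or, up to sign, as a transvection. In the second case every one-cylinder surface determines an identification of the representation space with the homology of the surface. These identifications are locally constant, hence equivariant. Properness excludes the first case. Hodge theory then recovers the curve, and a theorem of Apisa \cite{apisa} recovers the zeros.

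For cores of cylinders, twists are the usual shears, whose images in the mapping class group were studied in \cite{cs, hamenstadt} by means of trees of curves like those in Lemma \ref{tree}. Our surgery is related to the behavior of Dehn twists under Rauzy induction; see \cite{amy}. The use of a commuting conjugate in Lemma \ref{transvection} is in the spirit of Korkmaz \cite{korkmaz}, and the plan of identifying the monodromy before the map is that of \cite{aas, farb}.

\section{Preliminaries on strata and braid groups}

We regard a point $X=(C,\omega)$ of a stratum as a translation surface, denote by $Z$ the set of zeros of $\omega$, and use $\omega$ to identify tangent vectors to $X\setminus Z$ with complex numbers. We call $X$ a \emph{one-cylinder surface} if the complement of its horizontal saddle connections is a single horizontal cylinder. If all the $m_i$ are even, the \emph{parity} of $X$ is the Arf invariant of the quadratic form on $H_1(X,\Z/2)$ defined by $\omega$. This form takes the value $1$ on closed geodesics in $X\setminus Z$.

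\begin{prop}\label{flat}
Let $g\geq 3$.
\begin{enumerate}[label=(\alph*)]
\item (Kontsevich--Zorich) If $g\geq 4$ and all the $m_i$ are even, $\cH(\mu)$ has two non-hyperelliptic components, distinguished by parity. Otherwise it has exactly one.
\item One-cylinder surfaces are dense in $\cH(\mu)$.
\item (Apisa) Suppose that the $\on{GL}_2^+(\R)$-orbit of $X$ is dense in a non-hyperelliptic component $\cH$, and let $p\in X\setminus Z$. Then the orbit closure of $(X,p)$, in the stratum with one marked point, has dimension $\dim\cH+1$.
\end{enumerate}
\end{prop}

\begin{proof}
For (a) see \cite[Theorems 1 and 2]{kz}. Part (b) follows from the equidistribution of one-cylinder square-tiled surfaces \cite{dgzz}. Part (c) is the absence of periodic points in non-hyperelliptic components, proved in \cite{apisa}.
\end{proof}

We denote by $\cT_{h,m}$ the Teichm\"uller space, and by $\on{Mod}_{h,[m]}$ the orbifold fundamental group of $\cM_{h,[m]}$. The hyperbolic metric on the disc is normalized so that Teichm\"uller discs are isometrically embedded.

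\begin{prop}\label{teich}
Let $h\geq 2$ and $m\geq 0$.
\begin{enumerate}[label=(\alph*)]
\item A holomorphic map from the disc to $\cT_{h,m}$ does not increase distances.
\item Let $\tau$ be the monodromy of a holomorphic map from a punctured disc to $\cM_{h,[m]}$. Then a positive power of $\tau$ is a multitwist. If $\tau$ has finite order, the map has a limit in the coarse moduli space at the puncture.
\item The monodromy group of a non-constant holomorphic map from a smooth irreducible quasi-projective variety to $\cM_{h,m}$ preserves no non-empty multicurve.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite{royden, earlekra} for (a), \cite{imayoshi} for (b), and \cite[Theorem 1.2]{depoolsouto} for (c).
\end{proof}

Let $B_k$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{k-1}$, and let $B_k'$ be its commutator subgroup.

\begin{prop}\label{braid}
Let $k\geq 5$ be odd.
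\begin{enumerate}[label=(\alph*)]
\item The group $B_k'$ is perfect.
\item For $m<k$, every homomorphism $B_k\to S_m$ has cyclic image.
\item (Formanek) Let $U$ be an irreducible complex representation of $B_k$ with $2\leq\dim U\leq k-2$. Then $\dim U=k-2$, and up to a character $U$ is a composition factor of the Burau representation at a $k$-th root of unity $z\neq 1$. In particular, the eigenvalues of $\sigma_1$ on $U$ are some $y\in\C^*$, with multiplicity $k-3$, and $-yz$.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite{gorinlin} for (a), \cite{lin} for (b), and \cite{formanek} for (c).
\end{proof}

\section{Twists along monotone curves}

From now on $\cH$ is a non-hyperelliptic component of genus $g\geq 3$, and $\cP$ is its projectivization. Let $\widetilde{\cH}$ be the orbifold universal cover of $\cH$, and let $\Pi$ be its deck group. A point of $\widetilde{\cH}$ over $X$ identifies $\pi_1(\cH,X)$ with $\Pi$.

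A \emph{monotone curve} on $X$ is an oriented smooth simple closed curve in $X\setminus Z$ whose tangent vectors lie in an open half-plane bounded by a line through $0$. It is \emph{upward} if they lie in the upper half-plane. Corners will be rounded without comment. A \emph{deformation} of $(X,\gamma)$ is a path in $\cH$ together with a $C^1$-continuous family of monotone curves. It is an \emph{upward deformation} if all these curves are upward. Monotone and upward curves persist under small changes of $X$. Two monotone curves form a \emph{handle} if they meet transversally in exactly one point and their tangent vectors lie in a common such half-plane.

Let $\gamma$ be monotone, and let $p=\int_\gamma\omega\neq 0$. Then $\gamma$ develops to a simple closed curve $\bar\gamma$ in $\C/p\Z$. Let $K\subset\C$ be the set of vectors which point strictly to the right of $\gamma$ at each of its points. It is a non-empty open convex cone. For $w\in K$, the curves $\bar\gamma+sw$, for $0\leq s\leq 1$, are disjoint and fill the annulus $A_w$ bounded by $\bar\gamma$ and $\bar\gamma+w$. This annulus depends only on $w$ modulo $p$, so it is defined for all $w\in K+p\Z$.

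For a short vector $w_0\in K$, the curves $\gamma+sw_0$, for $|s|\leq 1/2$, fill an annulus $A\subset X\setminus Z$ isomorphic to $A_{w_0}$. Let $X_w$ be obtained from $X$ by removing $A$ and gluing in $A_w$ by translations. Its periods are affine functions of $w$, so we get a holomorphic map
\begin{equation}\label{graft}
(K+p\Z)/p\Z\longrightarrow\cH,\qquad w\longmapsto X_w.
\end{equation}
The set $K+p\Z$ is contractible, because any finitely many of the convex sets $K+jp$ have a common point. The \emph{twist} $t_\gamma\in\pi_1(\cH,X)$ is the loop traced by $X_w$ as $w$ moves in $K+p\Z$ from $w_0$ to $w_0+p$. Its monodromy is a Dehn twist about $\gamma$.

These loops can be chosen to vary continuously under small changes of $(X,\gamma,w_0)$. Hence $t_\gamma$ does not depend on $w_0$, and as an element of $\Pi$ it is constant along any deformation, lifted to $\widetilde{\cH}$. In particular, curves related by a deformation have conjugate twists.

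When $\gamma$ is upward we take $w_0$ real and positive, and set $\ell=\on{Im}p$. Each $A_w$ is then a union of horizontal segments. It has coordinates $(x,y)\in[0,1]\times\R/\ell\Z$, where $y$ is the height and $x$ is affine on each segment. An arc crossing $A_w$ is \emph{linear} if it is linear in these coordinates, and its \emph{rise} is the integral of $dy$ along it. If two upward curves $\gamma$ and $\delta$ form a handle, we write $\gamma*\delta$ for the upward curve obtained by resolving their crossing according to the orientations.

\begin{lemma}\label{relations}
\begin{enumerate}[label=(\alph*)]
\item Twists along disjoint monotone curves commute.
\item Let $\gamma$ be upward. Let $\delta$ be a monotone curve whose tangent vectors have arguments in $[0,\pi)$, and which meets $A$ in one linear arc. Let $\delta^+$ be obtained by increasing the rise of this arc by $\ell$. Then $\delta^+$ is a deformation of $\delta$, upward if $\delta$ is upward, and
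\[t_{\delta^+}=t_\gamma^{e}\,t_\delta\, t_\gamma^{-e}.\]
The sign $e=\pm1$ depends only on the side from which $\delta$ enters $A$, and is opposite for the two sides.
\item If upward curves $\gamma$ and $\delta$ form a handle, then $\gamma*\delta$ is an upward deformation of both, and $t_{\gamma*\delta}=t_\gamma^{e}t_\delta t_\gamma^{-e}=t_\delta^{-e}t_\gamma t_\delta^{e}$.
\item For every handle we have $t_\gamma t_\delta t_\gamma=t_\delta t_\gamma t_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two annuli can be chosen disjoint and varied independently.

(b) Suppose that $\delta$ crosses $A$ from left to right, with rise $r\geq 0$. For a large real number $R$, the loop $t_\gamma$ is given by the broken line with vertices $w_0$, $R$, $R+p$, $w_0+p$, on which $\on{Im}w\geq0$. In $X_w$, keep $\delta\setminus A$ and join its ends by the linear arc of rise $r+\on{Im}w$. This deforms $\delta$ to $\delta^+$ over the loop $t_\gamma$, which gives the formula. If $\delta$ crosses from right to left, use the vertices $w_0$, $R$, $R-p$, $w_0-p$ and the rise $r-\on{Im}w$. The loop is now $t_\gamma^{-1}$.

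(c) Take $A$ so thin that $\delta\cap A$ is one arc, of rise $r<\ell$. An upward arc across $A$ of rise less than $2\ell$ is the graph of a function $x(y)$. It is embedded if and only if $x(y+\ell)-x(y)$ vanishes nowhere, and the sign of this difference is then fixed by the endpoints. Hence embedded upward arcs with given endpoints and rise form a convex set. We may therefore assume that $\delta\cap A$ is linear. For the same reason $\gamma*\delta$, which crosses $A$ with rise $r+\ell$, is isotopic to $\delta^+$ through upward curves. Now apply (b), and then apply it again with the roles of $\gamma$ and $\delta$ exchanged. This exchange reverses the side.

(d) Rotating $\omega$ is a deformation, so we may assume that both curves are upward. The relation then follows from (c).
\end{proof}

We will often use that two group elements which commute and satisfy the braid relation are equal.

\begin{lemma}\label{onecyl}
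Let $X$ be a one-cylinder surface, let $c$ be the core of its cylinder, and let $\Lambda$ be the set of upward curves which cross the cylinder once.
\begin{enumerate}[label=(\alph*)]
\item Every $\alpha\in\Lambda$ forms a handle with $c$. The classes of $c$ and of the curves in $\Lambda$ generate $H_1(X,\Z)$.
\item For all $\alpha,\beta\in\Lambda$ there is $j\in\Z$ such that $t_c^jt_\alpha t_c^{-j}$ commutes with $t_\beta$.
\item The twist along any upward curve is conjugate to some $t_\alpha$, $\alpha\in\Lambda$, within the group generated by $\{t_\beta:\beta\in\Lambda\}$.
\item Any two upward curves on $X$ are related by an upward deformation.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By compactness, the tangent vectors of $\alpha$ and $c$ lie in a slightly rotated upper half-plane. The curve $c$, together with one arc from $c$ to $c$ through each horizontal saddle connection, cuts $X$ into discs.

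(b) We may assume that $\alpha$ and $\beta$ are straight in the cylinder and cross the saddle connections at different points. Along the loop $t_c$, the surface remains a one-cylinder surface, and the top of the cylinder makes one turn relative to the bottom. Hence the straight curve $\alpha_j$ obtained from $\alpha$ by $j$ extra turns is an upward deformation of $\alpha$, and its twist is conjugate to $t_\alpha$ by a power of $t_c$. For one value of $j$, the curve $\alpha_j$ is disjoint from $\beta$, and Lemma \ref{relations}(a) applies. Note also that $\alpha_{j+1}$ and $\beta$ form a handle.

(c) Suppose that an upward curve $\gamma$ meets $c$ in at least two points. Choose two of them which are consecutive along $c$. In a thin rectangle around the segment of $c$ between them, replace the two strands of $\gamma$ by two upward strands which cross. This splits $\gamma$ into two upward simple closed curves $\gamma_1$ and $\gamma_2$ which form a handle, and $\gamma$ is isotopic to $\gamma_1*\gamma_2$ through upward curves. Every upward curve meets $c$, so each $\gamma_i$ meets $c$ fewer times than $\gamma$. We conclude by Lemma \ref{relations}(c) and induction.

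(d) The same induction gives an upward deformation of $\gamma$ to a curve in $\Lambda$. Two curves $\alpha,\beta\in\Lambda$ are related by Lemma \ref{relations}(c), applied to the handle formed by $\alpha_{j+1}$ and $\beta$.
\end{proof}

\begin{lemma}\label{span}
Every $X\in\cH$ carries upward curves $\gamma_0,\dots,\gamma_r$ whose classes generate $H_1(X,\Z)$, and such that $\gamma_0$ and $\gamma_i$ form a handle for every $i\geq1$.
\end{lemma}

\begin{proof}
Outside a countable set of directions, the straight line flow has no saddle connections, and so it is minimal. Follow such an upward flow from a short horizontal segment until the first return, close up along the segment, and tilt the horizontal part. This gives $\gamma_0$.

Now choose such a direction in the upper half-plane, so close to the positive real axis that it is transverse to $\gamma_0$. Let $A$ be the annulus around $\gamma_0$. The separatrices, followed until they reach $A$, cut $X\setminus A$ into finitely many flow boxes. Take one flow line in each box, and close it up by a linear arc of positive rise in $A$. This gives $\gamma_1,\dots,\gamma_r$. The complement of the union of $A$ and these flow lines consists of one disc around each zero, so the classes generate.
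\end{proof}

We say that a homomorphism $\psi:\Pi\to G$ is \emph{degenerate} if it takes the same value on all twists. This value is then central in $\psi(\Pi)$, because the set of twists is stable under conjugation.

\begin{prop}\label{degenerate}
\begin{enumerate}[label=(\alph*)]
\item Any two upward curves, on any two surfaces in $\cH$, are related by an upward deformation. All twists are conjugate in $\Pi$.
\item Let $\psi:\Pi\to G$ be a homomorphism. Suppose that some $X\in\cH$ carries an upward curve $a$ and a horizontal closed geodesic $b\subset X\setminus Z$, meeting in one point, such that $\psi(t_a)=\psi(t_b)$. Then $\psi$ is degenerate.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Two upward curves on the same surface persist on a nearby one-cylinder surface, by Proposition \ref{flat}(b). They are therefore related, by Lemma \ref{onecyl}(d). Thus each surface determines one deformation class. This class is locally constant, and $\cH$ is connected. Finally, every monotone curve becomes upward after a rotation.

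(b) Let $\gamma$ be an upward curve on any surface $Y\in\cH$, with annulus $A$. By Poincar\'e recurrence, there is a horizontal segment $\sigma$ in $Y\setminus Z$ which leaves $A$ on the right and ends when it first returns to $A$, on the left. Closing $\sigma$ by a linear arc of non-negative rise gives a curve $\delta$, which forms a handle with $\gamma$. Consider the condition
\begin{equation}\label{cond}
\psi(t_\delta)=\psi(t_\gamma).
\end{equation}
By Lemma \ref{relations}(b), it does not depend on the closing arc. Nor does it depend on $\sigma$. Indeed, another such segment $\sigma'$ is disjoint from $\sigma$, and the closing arcs can be chosen so that $\delta$ and $\delta'$ are disjoint. If (\ref{cond}) holds, then $\psi(t_{\delta'})$ commutes with $\psi(t_\gamma)$ and satisfies the braid relation with it, so the two are equal.

Thus (\ref{cond}) is a property of $(Y,\gamma)$. The segment $\sigma$ persists under small changes of $(Y,\gamma)$, so this property is invariant under upward deformations. It holds for $(X,a)$, where we may take $\delta=b$. By (a), it always holds.

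Now let $Y\in\widetilde{\cH}$ be a one-cylinder surface. Taking $\gamma=\alpha\in\Lambda$ and $\delta=c$, we get $\psi(t_\alpha)=\psi(t_c)$. By Lemma \ref{onecyl}(c), the twists along all upward curves on $Y$ have the same image $\tau_Y$. Every point of $\widetilde{\cH}$ carries an upward curve which persists on a connected neighborhood, and $\tau_Y$ is the same for all one-cylinder surfaces $Y$ in that neighborhood. By density and connectedness, $\tau_Y$ is independent of $Y$. Every monotone curve deforms to an upward curve on a one-cylinder surface, so $\psi$ is degenerate.
\end{proof}

The hypothesis that $\cH$ is non-hyperelliptic enters through the next lemma.

\begin{lemma}\label{tree}
There is a surface $X\in\cH$, with non-hyperelliptic underlying curve, carrying horizontal and vertical closed geodesics $a_1,\dots,a_{2g-2},b,d$ in $X\setminus Z$ with the following intersections. For some $j$, the pairs $(a_i,a_{i+1})$, $(a_j,b)$ and $(b,d)$ meet in one point, and all other pairs are disjoint.
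\end{lemma}

\begin{proof}
Let $j=2$, or let $j=4$ and $g\geq4$. The prescribed intersection graph is a tree with $2g$ vertices, in which $a_j$ is trivalent. We apply Thurston's construction \cite{thurston}. Call the vertices horizontal and vertical alternately, take a unit square for each edge, and glue the squares at each vertex cyclically into a horizontal or vertical cylinder. On the resulting translation surface $X_j$, the cores have the required intersections. They form a basis for the homology of their regular neighborhood. The tree has a perfect matching, so the intersection form is unimodular, and the neighborhood has genus $g$ and one boundary component. Hence $X_j\in\cH(2g-2)$.

Suppose that $X_j$ has a hyperelliptic involution. It acts by $-1$ on $\omega$ and on homology. As the classes of the cores are independent, it preserves each cylinder, hence each square, and it fixes the center of each square. The cylinder around $a_j$ then contains three fixed points. This is impossible, because a rotation of a cylinder by the angle $\pi$ has two.

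We compare the parities of $X_2$ and $X_4$. In $H_1(X_j,\Z/2)$, the plane spanned by $b$ and $d$ has Arf invariant $1$. Its orthogonal complement has the basis $e_i=a_i$ for $i\neq j$, and $e_j=a_j+d$. The intersection graph of this basis is a path. Let $q$ be the quadratic form with $q(e_i)=1$ for all $i$. The form of $X_j$ vanishes on $e_j$, so it is the sum of $q$ and the $j$-th coordinate. This sum is $q+\ang{u_j,\cdot}$, where $u_2=e_1$ and $u_4=e_1+e_3$, and its Arf invariant is $\on{Arf}(q)+q(u_j)$. Since $q(u_2)=1$ and $q(u_4)=0$, the parities differ.

Finally, we break up the zero of $X_j$ into zeros of orders $m_1,\dots,m_n$, without changing the flat structure outside a small disc; see \cite[\S 4]{kz} and \cite[\S 8.1]{emz}. The cores are unaffected, and the curve remains non-hyperelliptic. If all the $m_i$ are even, the parity is preserved. By Proposition \ref{flat}(a), we reach every non-hyperelliptic component.
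\end{proof}

By Lemma \ref{relations}, the assignment $\sigma_i\mapsto t_{a_i}$ defines a homomorphism
\begin{equation}\label{chain}
B_{2g-1}\longrightarrow\Pi,
\end{equation}
whose image commutes with the twist $t_d$.

\section{Symplectic representations of small rank}

For a vector $v$ in a symplectic space, we write $T_v(u)=u+\ang{u,v}v$.

\begin{lemma}\label{transvection}
Let $W$ be a symplectic $\Q$-vector space of dimension at most $2g$, and let $\rho:B_{2g-1}\to\on{Sp}(W)$ have non-cyclic image. Suppose that $s\in\on{Sp}(W)$ commutes with the image of $\rho$ and is conjugate in $\on{Sp}(W)$ to $\rho(\sigma_1)$. Then $s-1$ or $s+1$ has rank one.
\end{lemma}

\begin{proof}
Set $k=2g-1$. By Proposition \ref{braid}(a), the image of $\rho$ is not solvable, so $W_\C$ has a composition factor $U$ of dimension at least $2$. Suppose that $\dim U\leq k-2$, and let $z$ be as in Proposition \ref{braid}(c). The number $z$ is determined by $U$, and every Galois conjugate of $U$ is a composition factor of $W_\C$. Now $z$ has at least two conjugates, and has four if $k=5$. In both cases $\dim W>k+1$, a contradiction. Therefore $\dim U\geq 2g-2$.

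The factor $U$ occurs in a generalized eigenspace of $s$, say with eigenvalue $\lambda$. Each quotient $\ker(s-\lambda)^{i+1}/\ker(s-\lambda)^i$ embeds in $\ker(s-\lambda)$, so $U$ occurs in $\ker(s-\lambda)$. This space has dimension greater than $g$, so it is not isotropic, and $\lambda=\pm1$. Multiplying $s$ and all the $\rho(\sigma_i)$ by $\lambda$, we may assume that $\lambda=1$. Then $P=(s-1)W_\C$ has dimension at most $2$, and $P^\perp=\ker(s-1)$. We have $P\neq0$, because the image of $\rho$ is not cyclic.

Suppose that $\dim P=2$. Then $P^\perp\cong U$ is irreducible of dimension $2g-2$. Its submodule $P\cap P^\perp$ is therefore zero, and $P$ is a non-degenerate plane. The same holds for the planes $P_i=(\rho(\sigma_i)-1)W_\C$. For two commuting conjugates of $s$, the associated planes are equal or orthogonal. Indeed, the second element preserves the first plane and its orthogonal complement, and a non-degenerate plane is not an orthogonal sum of two lines. Since $\sigma_i$ acts non-trivially on $P^\perp$, we deduce that $P_i\subset P^\perp$.

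The planes $P_i$ are pairwise distinct. To see this, recall that all pairs of adjacent generators of $B_k$ are conjugate, as are all pairs of distinct non-adjacent generators. As $k\geq5$, either kind of pair defines a connected graph on the generators. Thus if two of the planes were equal, all would be equal, and they would give a proper submodule of $P^\perp$.

It follows that $P^\perp$ is the orthogonal sum of $P_1,P_3,\dots,P_{2g-3}$. The plane $P_{2g-2}$ is orthogonal to all of these but the last, so $P_{2g-2}=P_{2g-3}$. This is a contradiction.
\end{proof}

Let $V=H_1(X,\Z)$, which we identify along $\widetilde{\cH}$, and let $\rho_0:\Pi\to\on{Sp}(V)$ be the monodromy. We fix the sign of the intersection form so that $\rho_0(t_\gamma)=T_{[\gamma]}$. A subgroup of finite index in $\Pi$ contains powers of the twists along the curves of Lemma \ref{span}, and so it acts irreducibly on $V_\C$.

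\begin{prop}\label{rep}
Let $W$ be a unimodular symplectic lattice of rank at most $2g$, and let $\rho:\Pi\to\on{Sp}(W)$ be a non-degenerate homomorphism. Then there is an isomorphism $\theta:V\to W$, preserving the forms up to a global sign, such that
\[\rho(\pi)=\pm\,\theta\rho_0(\pi)\theta^{-1}\qquad\text{for all }\pi\in\Pi.\]
\end{prop}

\begin{proof}
By Proposition \ref{degenerate}(b) we have $\rho(t_{a_1})\neq\rho(t_{a_2})$, so the composition of $\rho$ with (\ref{chain}) has non-cyclic image. We apply Lemma \ref{transvection} with $s=\rho(t_d)$. Since all twists are conjugate, there are $\lambda=\pm1$ and an integer $r\neq0$ such that
\[\rho(t_\gamma)=\lambda T_{v_\gamma}^{r}\]
for every monotone curve $\gamma$. Here $v_\gamma$ is a primitive vector, determined up to sign. Two distinct transvections $T_v^r$ and $T_{v'}^r$ satisfy the braid relation only if $r\ang{v,v'}=\pm1$. Hence $r=\pm1$, and after changing the sign of the form on $W$ we may assume that $r=1$.

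Let $X\in\widetilde{\cH}$ be a one-cylinder surface. Choose $u=\pm[c]$ so that $\ang{[\alpha],u}=1$ for all $\alpha\in\Lambda$, and fix $v_c$. By Proposition \ref{degenerate}(b), $\rho(t_\alpha)\neq\rho(t_c)$, so we may choose the signs of the $v_\alpha$ in such a way that $\ang{v_\alpha,v_c}=1$. Let $\alpha,\beta\in\Lambda$, and let $j$ be as in Lemma \ref{onecyl}(b). Two transvections commute only if their vectors are orthogonal. Applying $\rho_0$ and $\rho$, we find that
\[\ang{[\alpha]+ju,[\beta]}=0,\qquad\ang{v_\alpha+jv_c,v_\beta}=0.\]
Hence $\ang{[\alpha],[\beta]}=j=\ang{v_\alpha,v_\beta}$.

Thus the families $(u,[\alpha])_{\alpha\in\Lambda}$ and $(v_c,v_\alpha)_{\alpha\in\Lambda}$ have the same pairings. The first generates $V$. If $W'\subset W$ is generated by the second, then the quotient of $W'$ by its radical is isometric to $V$. Since $V$ is unimodular of rank $2g\geq\on{rank}W$, the radical is zero and $W'=W$. We obtain an isometry $\theta_X:V\to W$ such that
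\begin{equation}\label{theta}
\rho(t_\gamma)=\lambda\,\theta_X\rho_0(t_\gamma)\theta_X^{-1}
\end{equation}
for all $\gamma\in\Lambda$. By Lemma \ref{onecyl}(c), equation (\ref{theta}) holds for every upward curve $\gamma$ on $X$.

Now let $Y\in\widetilde{\cH}$ be arbitrary. The curves $\gamma_i$ of Lemma \ref{span} persist on a connected neighborhood of $Y$. If $X$ and $X'$ are one-cylinder surfaces in this neighborhood, then (\ref{theta}) gives $\theta_X[\gamma_i]=\pm\theta_{X'}[\gamma_i]$ for every $i$. The signs agree, because both maps are isometries and $\ang{[\gamma_0],[\gamma_i]}\neq0$ for $i\geq1$. Therefore $\theta_X=\pm\theta_{X'}$. The same argument shows that (\ref{theta}) determines the isometry $\theta_X$ up to sign.

By Proposition \ref{flat}(b) and the connectedness of $\widetilde{\cH}$, the pair $\pm\theta=\pm\theta_X$ is independent of $X$. For $\pi\in\Pi$, uniqueness gives $\theta_{\pi X}=\pm\rho(\pi)\theta_X\rho_0(\pi)^{-1}$, and the proposition follows.
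\end{proof}

The map $\cH\to\cP$ is a $\C^*$-bundle, so $\Pi$ surjects onto $\pi_1(\cP)$. We view monodromy representations over $\cP$ as representations of $\Pi$.

\begin{cor}\label{period}
Let $h\leq g$, and let $f:\cP\to\cA_h$ be a holomorphic map with monodromy $\rho$. Suppose that $\rho$ is non-degenerate; this holds whenever the image of a twist has infinite order. Then $h=g$, and there is a flat isomorphism $\theta$ on first homology, defined up to sign, which identifies $f(C,[\omega])$ with the principally polarized Jacobian of $C$.
\end{cor}

\begin{proof}
If $c$ is the core of a cylinder, the source of (\ref{graft}) is a punctured disc, so $\rho(t_c)$ is quasi-unipotent \cite[Lemma 4.5]{schmid}. The representation $\rho$ is semisimple \cite[Theorem 7.25]{schmid}. If it is degenerate, then $\rho(t_c)$ is central, hence diagonalizable, hence of finite order. This proves the claim about twists of infinite order.

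Let $\theta$ be given by Proposition \ref{rep}. On a connected finite \'etale cover of $\cP$ which is a quasi-projective variety, $\theta$ is a global flat section of $\on{Hom}(V,W)$. By Schur's lemma it spans the space of such sections. By the theorem of the fixed part \cite[Theorem 7.22]{schmid}, this space is a Hodge substructure of weight $0$. It is one-dimensional, so $\theta$ is an isomorphism of Hodge structures. The positivity of the two polarizations now forces $\theta$ to preserve them.
\end{proof}

\section{Proof of Theorem \ref{families}}

Let $f:\cP\to\cM_{h,[m]}$ be as in the theorem, and let $\psi:\Pi\to\on{Mod}_{h,[m]}$ be its monodromy. Let $\rho:\Pi\to\on{Sp}_{2h}(\Z)$ be the induced action on the homology of the closed surface.

\begin{lemma}\label{psi}
The homomorphism $\psi$ is non-degenerate.
\end{lemma}

\begin{proof}
Let $c$ be the core of a cylinder on a surface in $\cH$. Then (\ref{graft}) gives a holomorphic map from a punctured disc to $\cP$, with monodromy $t_c$. At the puncture, the modulus of the cylinder around the non-separating curve $c$ tends to infinity. The map therefore leaves every compact subset of $\cP$. As $f$ is proper, its composition with $f$ leaves every compact subset of $\cM_{h,[m]}$. In particular, $f$ is not constant. By Proposition \ref{teich}(b), a power of $\psi(t_c)$ is a non-trivial multitwist.

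If $\psi$ were degenerate, this multitwist would be central in $\psi(\Pi)$, and $\psi(\Pi)$ would preserve the multicurve supporting it. This contradicts Proposition \ref{teich}(c), applied to a finite \'etale cover of $\cP$ which is a variety and on which the marked points are ordered.
\end{proof}

\begin{lemma}\label{rho}
The homomorphism $\rho$ is non-degenerate.
\end{lemma}

\begin{proof}
Let $G\subset\on{Mod}_{h,[m]}$ be the image of $B'_{2g-1}$ under (\ref{chain}) and $\psi$. By Proposition \ref{braid}(a) it is perfect. By Proposition \ref{braid}(b) it fixes each marked point, because $m<2g-1$.

Suppose that $\rho$ is degenerate. Then the image of $G$ in $\on{Mod}_h$ lies in the Torelli group. This group is residually a finite $2$-group \cite{paris}, so the image is trivial. By the Birman exact sequences, $G$ lies in the pure braid group of a closed surface of genus $h$, which is an iterated extension of a surface group by free groups. Such a group has no non-trivial perfect subgroup, so $G=1$. Hence $\psi(t_{a_1})=\psi(t_{a_2})$. By Proposition \ref{degenerate}(b), this contradicts Lemma \ref{psi}.
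\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
By Lemma \ref{rho} and Corollary \ref{period}, we have $h=g$. Let $\mathcal C$ be the universal curve over $\cP$, and let $\mathcal C'$ be the family of curves defined by $f$. Their Jacobians are identified by $\pm\theta$.

The space $\on{Isom}(\mathcal C,\mathcal C')$ is finite and unramified over $\cP$. The isomorphisms inducing $\pm\theta$ form an open and closed subspace $I$. By the Torelli theorem \cite[Theorem 12.1]{milne}, $I$ has exactly one point over each non-hyperelliptic curve. Such curves are dense in $\cP$, by Lemma \ref{tree}. Thus the reduced component of $I$ which dominates $\cP$ is finite and bimeromorphic over $\cP$. Since $\cP$ is smooth, this component is a section, and $\mathcal C\cong\mathcal C'$. We may therefore write $f(C,[\omega])=(C,S(X))$, where $X=(C,\omega)$.

It remains to show that $S(X)\subset Z$. We follow the argument of Apisa \cite{apisa} for holomorphic sections. For $|z|<1$, let $X^z$ be the translation surface defined by $\omega+z\bar\omega$. These surfaces form a holomorphic disc in $\cH$, which projects to a Teichm\"uller disc in $\cT_{g,0}$. The map $f$ lifts this disc holomorphically to $\cT_{g,m}$. By Proposition \ref{teich}(a), there is a quasiconformal map
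\[(X,S(X))\longrightarrow(X^z,S(X^z))\]
which is homotopic, on the closed surface, to the affine map $X\to X^z$, and whose dilatation is no larger. By Teichm\"uller's uniqueness theorem, it is the affine map. Moreover, $S(X)$ is unchanged when $\omega$ is rescaled. It follows that
\[\mathcal N=\{(X,p):X\in\cH,\ p\in S(X)\setminus Z\}\]
is a closed $\on{GL}_2^+(\R)$-invariant analytic subset of the stratum with one marked point.

Suppose that $\mathcal N$ is non-empty. Then it has the same dimension as $\cH$, and its image in $\cH$ is open. This image contains a surface with dense orbit, by the ergodicity theorem of Masur and Veech \cite{masur, veech}. This contradicts Proposition \ref{flat}(c).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{prop}\label{proper}
Let $\cP'$ be any component of a projectivized stratum of genus $g'$, where $2\leq g'\leq g$, and let $\phi:\cP\to\cP'$ be a proper holomorphic map. Then $\cP'=\cP$ and $\phi$ is isomorphic to the identity.
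\end{prop}

\begin{proof}
Let $n'\leq 2g'-2$ be the number of zeros of the forms in $\cP'$. The map $\cP'\to\cM_{g',[n']}$ which marks the zeros is finite, because a stratum with ordered zeros is closed in $\cM_{g',n'}$. By Theorem \ref{families}, we have $g'=g$ and $\phi(C,[\omega])=(C,[\omega'])$, where every zero of $\omega'$ is a zero of $\omega$.

Locally on $\cP$, order the zeros $z_1,\dots,z_n$ of $\omega$, and write $\on{div}(\omega'/\omega)=\sum c_iz_i$, with constant integers $c_i$. Suppose that exactly $k>0$ of the $c_i$ are non-zero. By the Riemann--Hurwitz formula, the map $\omega'/\omega:C\to\mathbb P^1$ has at most $2g-2+k$ branch points other than $0$ and $\infty$. Up to scaling, such covers depend on at most $2g-3+k$ parameters. The remaining $n-k$ points contribute at most $n-k$ more. Hence $\dim\cP\leq 2g-3+n$, whereas $\dim\cP=2g-2+n$. We conclude that $k=0$, that is, $[\omega']=[\omega]$.
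\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi:\cP\to\cP'$ be a biholomorphism. Replacing $\phi$ by its inverse if necessary, we may assume that $g'\leq g$. Parts (a) and (b) now follow from Proposition \ref{proper}.

For (c), we first note that the generic stabilizer of $\cP'$ is trivial. It is a finite normal subgroup of $\pi_1(\cP')$, so it commutes with a subgroup of finite index. By Schur's lemma it acts on homology by $\pm1$. This action is faithful, and $-1$ is excluded by Lemma \ref{tree}.

The universal cover $\widetilde{\cP}'$ maps to a Teichm\"uller space with discrete fibers, so every holomorphic map $\C\to\widetilde{\cP}'$ is constant. Over a small ball $B$ in an orbifold chart of $\cP$, identify $\cH$ with $B\times\C^*$. The composition $\cH\to\cH'\to\cP'$ lifts to a map $B\times\C\to\widetilde{\cP}'$, which factors through $B$ and has open image. The monodromy around $\C^*$ fixes this open set pointwise, so it is trivial. Hence $\phi$ descends to a holomorphic map $\cP\to\cP'$. The same applies to $\phi^{-1}$, and (c) follows from (a) and (b).
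\end{proof}

\end{document}
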